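\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\crk}{crk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
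\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}
\raggedbottom

\title[Non-degeneracy of regular matroids]
{Connected regular matroids are Kazhdan--Lusztig non-degenerate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kazhdan--Lusztig polynomial of a matroid has degree less than half
the rank. We show that for a connected regular matroid every coefficient
allowed by this bound is positive. This proves the non-degeneracy
conjecture of Gedeon, Proudfoot and Young, in particular for all
\(2\)-connected graphs. The proof constructs classes in the local
intersection cohomology of a matroid Schubert variety from \v Cech
cocycles of logarithmic forms.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Kazhdan--Lusztig polynomial} \(P_M(t)\) of a loopless matroid
of rank \(r>0\) has nonnegative coefficients and degree less than
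\(r/2\)~\cite{EPW,BHMPW}. The matroid is \emph{non-degenerate} if the
degree equals \(\lfloor(r-1)/2\rfloor\). Gedeon, Proudfoot and Young
conjectured that \(P_M\) is always real-rooted, and that every connected
regular matroid is non-degenerate~\cite[Conjectures~3.2 and~2.5]{GPY}.

The first conjecture is false. Cheng and Liu found non-unimodal
examples~\cite{CL}, and Eberhardt showed that the extended binary Golay
matroid is a counterexample~\cite{Eb}. The second has been verified in
families whose polynomials are known, such as cycles and thagomizer
graphs~\cite{GPY}, fans and wheels~\cite{LXY}, and complete
graphs~\cite{FL}. Ferroni and Vecchi proved that matroids with a free
basis are non-degenerate~\cite[Theorem~1.4]{FV}. As far as we know, the
conjecture was open even for graphs. We prove it in general
(Theorem~\ref{thm:main}).

\begin{theorem*}
Let \(M\) be a connected regular matroid of rank \(r\geq1\). Then the
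coefficient of \(t^i\) in \(P_M(t)\) is positive for all
\(0\leq i<r/2\).
\end{theorem*}

Neither hypothesis can be omitted, since Boolean matroids and finite
projective geometries have \(P_M=1\).

Here is an outline of the argument. It suffices to treat the coefficient
\(\tau(M)\) of \(t^k\) in rank \(2k+1\). This coefficient is positive
once a certain skyscraper sheaf occurs in the direct image of the
constant sheaf on the open cell of the matroid Schubert variety. Let
\(F\) be a flat such that \(M|F\) and \(M/F\) are connected. The first
condition gives a rational function \(f\) whose product with every linear
form is logarithmic. The second gives a \v Cech cocycle with values in
linear forms. Their product yields the required skyscraper sheaf when
\(\rk F=k+1\). Coefficients of linear forms become coefficients of
cohomology classes here, so a representation in characteristic zero is
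essential. This step was suggested by the work of Everitt and Turner on
the natural sheaf of an arrangement~\cite{ET}.

A flat of exactly this rank need not exist. We reduce to a
\(3\)-connected matroid with triangles attached, and use binary matroid
theory to descend through connected flats in controlled steps. If a step
passes rank \(k+1\), we correct for this by contracting elements. The
correction uses the geometry behind the deletion formula of Braden and
Vysogorets~\cite{BV}.

\section{Schubert varieties and top weights}

Our matroid terminology is that of~\cite{Ox}. All matroids are loopless,
and parallel elements may be identified at any time. We put
\(\tau(M)=0\) in even rank.

Until the end of Section~\ref{sec:contraction}, \(N\) is the matroid of
a finite family \(E\) of nonzero linear forms on a complex vector space
\(V\) of dimension \(r\). The forms span \(V^*\), and all linear algebra
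is defined over \(\Q\). Write \(U(N)\) for the complement of the
hyperplanes. For \(S\subseteq E\), let \(\spn S\subseteq V^*\) be its span
and \(V_S\subseteq V\) its zero space. For a flat \(F\), put
\[
 \Lambda(F)=\spn F\cap\spn{E\setminus F}.
\]
If \(N\) is connected, this is nonzero unless \(F=\varnothing\) or
\(F=E\).

The \emph{Schubert variety} \(Y=Y(N)\) is the closure of \(V\) in
\((\PP^1)^E\). We recall its basic properties
from~\cite{EPW,PXY}; see also~\cite[Section~1.1]{BV}. The group \(V\)
acts on \(Y\) by translation. The orbits \(O_F\cong V/V_F\) are indexed
by flats, and a coordinate \(e\) is finite on \(O_F\) exactly when
\(e\in F\). We call \(O_\varnothing\) the \emph{vertex}. The closure of
\(O_F\) is \(Y_F=Y(N|F)\), and forgetting coordinates gives a retraction
\(\pi\colon Y\to Y_F\).

For \(\sigma\subseteq E\), let \(U_\sigma\) be the open set where the
coordinates in \(\sigma\) are finite. The \emph{slice} where they vanish
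is \(Y(N/\cl\sigma)\). Translation by any complement of \(V_\sigma\)
gives
\[
 U_\sigma\cong Y(N/\cl\sigma)\times\A^{\rk\sigma}.
\]
Finally, let \(X\) be the open set where all coordinates are nonzero,
and put \(X_F=X\cap Y_F\). The intersection cohomology of \(X\) equals
the local intersection cohomology at the vertex. It vanishes in odd
degrees. In degree \(2i\) it is a sum of copies of \(\Q(-i)\), and their
number is the coefficient of \(t^i\) in \(P_N\).

A \emph{module} will mean a mixed Hodge module~\cite{Sa}. Direct images
are derived. We write \(\cH^q\) for cohomology modules, \(H^q\) for
hypercohomology, \(W\) for the weight filtration and \(\Gr\) for its
graded pieces. Let \(\IC_F\) be the intersection complex of \(Y_F\), of
weight \(\rk F\), and put \(\IC=\IC_E\) and \(\delta=\IC_\varnothing\).
Let \(\nabla=\nabla(N)\) be the direct image of \(\Q_V[r]\), and write
\(\nabla_F=\nabla(N|F)\).

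For a module \(K\), let \(K^\sigma\) be the direct image of
\(K|_{U_\sigma}\). The inclusion of \(U_\sigma\) is affine, so
\(K\mapsto K^\sigma\) is an exact functor on modules. In particular,
\(\nabla\) is a module. It has no nonzero submodule supported outside
\(V\), so \(W_r\nabla=\IC\) and every nonzero submodule contains \(\IC\).

\begin{definition}[Bounded modules]
A module is \emph{bounded by \(n\)} if its composition factors are of the
form \(\IC_F(-b)\) with \(b+\rk F\leq n\). For such a module put
\[
 \Top_n(K)=\Gr_{2n}H^0(X,K).
\]
A complex is bounded by \(n\) if its cohomology modules are. We say that
a simple module \emph{occurs} in \(K\) if it is a composition factor.
\end{definition}

\begin{lemma}\label{lem:top}
\begin{enumerate}
\item The module \(\nabla\) is bounded by \(r\).
\item The functor \(\Top_n\) is exact and gives the multiplicity space of
\(\delta(-n)\). If a complex \(C\) is bounded by \(n\), then
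\(\Top_n(\cH^qC)=\Gr_{2n}H^q(X,C)\).
\item If \(r=2k+1\) and \(\delta(-k-1)\) occurs in \(\nabla\), then
\(\tau(N)>0\).
\end{enumerate}
\end{lemma}

\begin{proof}
In the Grothendieck group, express the \(\IC_F\) through the extensions
by zero of the constant modules on the orbits. The transition matrix is
unitriangular, with entries polynomial in \([\Q(-1)]\). Inverting it
shows that the extension by zero of \(\Q_V[r]\) has composition factors
\(\IC_F(-i)\) with \(i\geq0\). Duality gives~(1).

The weights of \(H^*(X,\IC_F(-b))\) are \(2b+2i\), where \(2i<\rk F\)
unless \(F=\varnothing\). So among simple modules bounded by \(n\), only
\(\delta(-n)\) contributes to weight \(2n\). This proves~(2).

In~(3), the factor has weight \(r+1\), so it is a submodule of
\(\nabla/\IC\). The costalk of \(\nabla\) at the vertex vanishes. Hence
the costalk of \(\IC\) is nonzero in degree \(1\). Dually, its stalk is
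nonzero in degree \(-1\), where it has dimension \(\tau(N)\).
\end{proof}

For a flat \(F\) of rank \(n\), let \(\cL(F)\) be the span of the
functions \(1/\prod_{e\in I}e\), where \(I\) runs over the bases of
\(F\). Multiplication by a volume form identifies \(\cL(F)\) with
\(H^n(U(N|F))\)~\cite{OT}, which is pure of weight \(2n\). Thus
\(\Top_r(K)\subseteq\cL(E)\) for \(K\subseteq\nabla\).

Let \(K\) be bounded and let \(G\) be a flat. On \(U_G\), the composition
factors of \(K\) are pulled back from the slice. Pullback along an affine
space is fully faithful on derived categories, so
\[
 K|_{U_G}=K_{/G}\boxtimes\Q[\rk G]
\]
for a module \(K_{/G}\) on \(Y(N/G)\). The modules \(\IC_{/G}\) and
\(\nabla_{/G}\) are those attached to \(N/G\). For a rank-one flat
\(e\), the residue along the slice is natural in \(K\) and is given on
\(\cL(E)\) by \(\Res_e\omega=(e\omega)|_{e=0}\). Hence
\begin{equation}\label{eq:res}
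 \Res_e\Top_r(K)\subseteq\Top_{r-1}(K_{/e})
 \qquad\text{for }K\subseteq\nabla.
\end{equation}

Now fix a flat \(F\) of rank \(n\) and corank \(j\). If \(\sigma\cup F\)
spans \(V^*\) and \(K\) is a subquotient of \(\nabla\), put
\[
 O=U_\sigma\cap\pi^{-1}(X_F),\qquad
 \Gamma_\sigma(K)=\Gr_{2n}H^{-j}(O,K).
\]
Then \(\Gamma_\sigma(\nabla)=\cL(F)\). Call a flat \(G\supseteq\sigma\)
\emph{transversal} if \(\spn G\cap\spn F=\spn{G\cap F}\).

\begin{lemma}[Residue criterion]\label{lem:criterion}
We have \(\Gr_{2n}H^q(O,K)=0\) for \(q<-j\). In particular,
\(\Gamma_\sigma\) is left exact. Let \(K\subseteq\nabla\) and
\(\omega\in\cL(F)\), and suppose that for every transversal \(G\) either
\begin{enumerate}
\item \(K=\nabla\) on \(U_G\), or
\item \(\omega=(\varphi/h)\,\omega'\) with \(\varphi\in\spn G\),
\(h\in F\setminus G\) and \(\omega'\in\cL(F)\).
\end{enumerate}
Then \(\omega\in\Gamma_\sigma(K)\).
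\end{lemma}

\begin{proof}
Let \(G\supseteq\sigma\) be a flat of corank \(c\). The set \(O\cap O_G\)
is the complement of an arrangement of rank \(\rk(G\cap F)\leq n-c\),
with equality exactly when \(G\) is transversal. Its \(a\)-th cohomology
has weight \(2a\) and vanishes above this rank. The module \(K_{/G}\) is
bounded by \(c\), so its costalk \(K^!\) at the vertex lies in degrees
\(\geq0\) and weights \(\leq2c\). Consider the weight \(2n\) part of the
cohomology of \(K\) with supports in \(O\cap O_G\). It vanishes unless
\(G\) is transversal. It also vanishes in degrees below \(-j\), and in
degree \(-j\) it is
\begin{equation}\label{eq:support}
 H^{n-c}(O\cap O_G)\otimes\Gr_{2c}H^0(K^!).
\end{equation}
Filtering \(O\) by orbits gives the first assertion.

Put \(D=\nabla/K\), and suppose that the image \(x\in\Gamma_\sigma(D)\)
of \(\omega\) is nonzero. Add the orbits in order of decreasing
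dimension, and let \(O_G\) be the first at which \(x\) becomes nonzero.
On this open set, \(x\) comes from a nonzero element
of~\eqref{eq:support} for \(D\). So \(G\) is transversal and~(1) fails.
Now \(H^0(D^!)\) is a submodule of \(D_{/G}\). By
Lemma~\ref{lem:top}(2), its weight \(2c\) part injects into the stalk.
Thus \(x\) has nonzero restriction to \(O\cap O_G\).

The restriction of \(\omega\) lies in
\(H^{n-c}(O\cap O_G)\otimes H^c(U(N/G))\). It is represented by
\[
 \lim_{s\to\infty}s^c\,\omega(v+sw),\qquad v\in V,\ w\in V_G,
\]
as one sees on wedge products of the forms \(\dlog e\). This limit is
finite for every element of \(\cL(F)\), because a basis of \(F\) has at
least \(c\) elements outside \(G\). By~(2) it is zero for \(\omega\), a
contradiction.
\end{proof}

\section{Composition factors from \v Cech cocycles}

Keep the flat \(F\), and assume \(j\geq1\). Let \(\Delta\) be the
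independence complex of \(N/F\). Cochains are alternating functions on
tuples from \(E\setminus F\), and \(d\) is the coboundary of the full
simplex on this set.

\begin{proposition}\label{prop:cech}
Let \(\IC\subseteq K\subseteq\nabla\). Let \(a\) be a \((j-1)\)-cochain
with values in \(\cL(F)\), supported on the bases of \(N/F\). Suppose
that \((da)_\sigma\in\Gamma_\sigma(K)\) for every \((j+1)\)-set
\(\sigma\) spanning \(N/F\). Then there are a submodule
\(\cS\subseteq\nabla/K\), supported on \(Y_F\) and bounded by \(n\), and
a class \(\lambda\in\Top_n(\cS)\) with the following property.

Let \(z\) be a reduced \((j-1)\)-cycle of \(\Delta\), and let
\(\Omega\subseteq Y_F\) be an open set with \(K=\IC\) on
\(\pi^{-1}(\Omega)\). Then there is a morphism
\[
 \Theta\colon\cS|_\Omega\longrightarrow(\nabla_F/W_r\nabla_F)|_\Omega
\]
which takes \(\lambda\) to the class of \(a(z)\) in
\(\Gr_{2n}H^0(X_F\cap\Omega,-)\).
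\end{proposition}

\begin{proof}
Put \(D=\nabla/K\). Let \(C(D)\) be the \v Cech complex with terms
\(D^\sigma\) in degree \(|\sigma|-1\), for
\(\varnothing\ne\sigma\subseteq E\setminus F\). The sets \(U_e\) with
\(e\notin F\) cover the complement of \(i\colon Y_F\to Y\). So there is
an exact sequence
\begin{equation}\label{eq:boundary}
 \cH^{-1}\pi_*D\longrightarrow\cH^{-1}\pi_*C(D)\longrightarrow
 \cH^0i^!D,
\end{equation}
whose last term is a submodule of \(D\). The sets \(\sigma\) spanning
\(N/F\) give a subcomplex \(C_{\mathrm{sp}}(D)\). The faces of \(\Delta\)
give a quotient complex \(C_\Delta(D)\).

We first construct \(\cS\) and \(\lambda\). Let \(\sigma\) be spanning.
Then \(D^\sigma\) is an iterated extension of shifted direct images of
\(\Q(-b)\) from orbits \(O_G\), with \(G\supseteq\sigma\) and
\(b+\rk G\leq r\). The map \(\pi\colon O_G\to O_{G\cap F}\) is a linear
surjection, and \(\rk(G\cap F)\leq\rk G-j\). By Lemma~\ref{lem:top}(1),
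\(\pi_*D^\sigma\) is bounded by \(n\). Hence so is
\(\cP=\cH^{-1}\pi_*C_{\mathrm{sp}}(D)\). Lemmas~\ref{lem:top}(2)
and~\ref{lem:criterion} give
\[
 \Top_n(\cP)=\ker\Bigl(d\colon\bigoplus_{I}\Gamma_I(D)\longrightarrow
 \bigoplus_{\sigma}\Gamma_\sigma(D)\Bigr),
\]
where \(I\) runs over bases and \(\sigma\) over spanning \((j+1)\)-sets.
Thus \(a\) defines a class in \(\Top_n(\cP)\). Let \(\cS\) and
\(\lambda\) be the images of \(\cP\) and this class in \(\cH^0i^!D\).

To construct \(\Theta\), work over \(\Omega\). Write \(h^q(C)\) for
\(\cH^q\pi_*C\) modulo \(W_r\). This is a cohomological functor. If
\(\sigma\) is a possibly empty face of \(\Delta\), we can choose the
complement of \(V_\sigma\) inside \(V_F\). On \(U_\sigma\), the map
\(\pi\) then factors through the slice, which is projective. So
\(\pi_*\IC^\sigma\) is pure of weight \(r\). It follows that
\[
 h^q(\IC)=h^q(C_\Delta(\IC))=0\qquad(q\leq0).
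\]
Since \(\nabla^\sigma=\nabla\) and \(\pi_*\nabla=\nabla_F[j]\), we obtain
\[
 h^{-1}(C_\Delta(D))=h^{-1}(C_\Delta(\nabla))
 =H^{j-1}(\Delta)\otimes\nabla_F/W_r\nabla_F.
\]
Evaluation on \(z\) gives a morphism
\(\cH^{-1}\pi_*C(D)\to\nabla_F/W_r\nabla_F\). It kills the image of the
first term of~\eqref{eq:boundary}. Indeed, \(h^{-1}(D)=h^{-1}(\nabla)\)
is zero for \(j\geq2\), and for \(j=1\) it maps to constant cochains. The
morphism therefore descends to \(\cS\), and this is \(\Theta\).

The map \(C_{\mathrm{sp}}(D)\to C_\Delta(D)\) factors through the terms
\(D^I\) indexed by bases. There our class is the image of \((a_I)_I\), so
\(\Theta(\lambda)\) is the class of \(\sum_Iz_Ia_I=a(z)\).
\end{proof}

\section{Connected flats}

We now produce cochains to which Proposition~\ref{prop:cech} applies. Let
\(\cB(N)\) be the space of rational functions \(f\) such that
\(xf\in\cL(E)\) for all linear forms \(x\). To attach an \emph{ear} at an
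element \(p\) is to add a new coordinate \(c\) and the two elements \(c\)
and \(d=p-c\). We call \(p\) the \emph{base} of the ear \(\{c,d\}\).

\begin{lemma}\label{lem:forms}
If \(N\) is connected, then \(\cB(N)\neq0\). If \(f\in\cB(N)\) and \(N'\)
is obtained by attaching an ear \(\{c,d\}\) at \(p\), then
\(fp/(cd)\in\cB(N')\).
\end{lemma}

\begin{proof}
Let \(f\in\cB(N|S)\), and let \(\sigma\) be a circuit of \(N/\cl S\)
which is independent in \(N\). After rescaling,
\(\varphi=\sum_{c\in\sigma}c\) is a nonzero element of \(\spn S\). Put
\(f'=f\varphi/\prod_{c\in\sigma}c\). For \(x\in\spn S\) and
\(e\in\sigma\),
\[
 xf'=\sum_{e'\in\sigma}\frac{xf}{\prod_{c\ne e'}c},\qquad
 ef'=\frac{\varphi f}{\prod_{c\ne e}c}.
\]
So \(f'\in\cB(N|(S\cup\sigma))\). This includes the assertion about ears.
For the first assertion, start with \(S=\{e\}\) and \(f=e^{-2}\). As long
as \(S\) does not span, a suitable \(\sigma\) exists, since \(\cl S\) is
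not a separator.
\end{proof}

\begin{lemma}\label{lem:three}
A connected matroid of rank at least \(2\) has at least three rank-one
flats whose contraction is connected.
\end{lemma}

\begin{proof}
Assume that the matroid is simple. If the contraction of some element
\(e\) is disconnected, the matroid is a parallel connection at \(e\) of
two smaller connected matroids of rank at least
\(2\)~\cite[Section~7.1]{Ox}. By induction, each of them supplies two
suitable elements other than \(e\).
\end{proof}

A complete flag of flats
\(\varnothing=G_0\subset\dots\subset G_j\) of a matroid of rank \(j\)
defines a \emph{flag cochain} \(\alpha\). Its value on
\((e_1,\dots,e_j)\) is the sign of the permutation \(w\) if
\(e_a\in G_{w(a)}\setminus G_{w(a)-1}\) for all \(a\), and is zero if
there is no such permutation. It is supported on bases. It is pulled back
from a simplex with \(j\) vertices, so \(d\alpha=0\).

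\begin{lemma}\label{lem:flag}
Consider affine hyperplanes in \(\A^j\), \(j\geq1\), with no common
point, whose linear parts form a connected matroid \(Q\) of rank \(j\).
Let \(v_I\) be the intersection point of a basis \(I\), and let \(p\) be
one of the defining functions. Then there are a flag cochain \(\alpha\)
and a reduced \((j-1)\)-cycle \(z\) of the independence complex of \(Q\)
such that
\[
 \sum_Iz_I\alpha_I\,p(v_I)\ne0.
\]
\end{lemma}

\begin{proof}
For \(j=1\), let \(z\) be the difference of two elements defining
distinct points. Let \(j\geq2\), and let \(\sigma\) be a minimal set of
hyperplanes with no common point. It is a circuit of \(Q\). By
Lemma~\ref{lem:three}, there is a rank-one flat \(G\) with \(Q/G\)
connected, \(p\notin G\) and \(\sigma\not\subseteq G\). Then
\(|\sigma\cap G|\leq1\). Choose \(e\in G\), taking \(e\in\sigma\) if
possible.

Restrict the hyperplanes outside \(G\) to the hyperplane \(e\). They have
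no common point, so induction gives \(\alpha'\) and \(z'\) for \(Q/G\).
The deletion \(Q\setminus G\) has rank \(j\). The reduced homology of an
independence complex vanishes below its dimension~\cite{Bj}, so \(z'\) is
the boundary of a chain \(w\) in that of \(Q\setminus G\). Put
\(z=e*z'-w\), and extend the flag of \(\alpha'\) by \(G_1=G\). The new
cochain \(\alpha\) vanishes on bases disjoint from \(G\), so the sum is
unchanged.
\end{proof}

\begin{proposition}\label{prop:flat}
Let \(N_0\) be connected, with ground set \(E_0\). Let \(F\) be a flat of
rank \(n\) and corank \(j\), where \(1\leq j<n\), such that \(N_0|F\) and
\(N_0/F\) are connected.
\begin{enumerate}
\item Let \(0\neq f\in\cB(N_0|F)\), and let \(v\) be a vector not
annihilated by \(\Lambda(F)\). There are \(\varphi\in\Lambda(F)\) with
\(\varphi(v)\neq0\) and \(K'\subseteq\nabla_F\) with
\(\varphi f\in\Top_n(K')\), such that \(K'/W_{n+j}K'\) is a subquotient
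of \(\nabla(N_0)\).
\item Let \(p_1,\dots,p_u\in E_0\setminus F\), with \(u\geq0\), be
parallel or equal in \(N_0/F\). Obtain \(N\) by attaching an ear
\(\{c_l,d_l\}\) at each \(p_l\). Let \(Z\) be the union of the orbits
\(O_H\subseteq Y(N)\) with \(H\cap E_0\subseteq F\). Then
\(\delta(-n-u)\) occurs in a submodule of \(\nabla(N)/\IC\) supported on
\(Z\).
\end{enumerate}
\end{proposition}

\begin{proof}
We treat both parts together. In~(1) put \(u=0\), and in~(2) choose any
\(f\) and \(v\) as in~(1). Let \(p=p_1\), or any element outside \(F\) if
\(u=0\). Rescale so that \(p_l-p\in\spn F\) for all \(l\).

\emph{The cochain.} For a basis \(I\) of \(N_0/F\), let \(\pr_I\) be the
projection to \(\spn F\) along \(\spn I\). The elements outside \(F\)
define hyperplanes in \(v+V_F\). These have no common point, by the
choice of \(v\). Take \(\alpha\) and \(z\) from Lemma~\ref{lem:flag} and
put
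\[
 \psi_I=\alpha_I\pr_I(p),\qquad\varphi=\psi(z).
\]
We have \(\psi_I\equiv\alpha_Ip\) modulo \(\spn I\). Since \(d\alpha=0\)
and hence \(\alpha(z)=0\), this gives
\[
 (d\psi)_\sigma\in\spn\sigma\cap\spn F,\qquad\varphi\in\Lambda(F).
\]
Moreover \(\pr_I(p)(v)=p(v_I)\), so \(\varphi(v)\neq0\). Replacing \(p\)
by \(p_l\) does not change \(d\psi\).

Consider the flat \(F'=F\cup\{d_1,\dots,d_u\}\) of \(N\). It has rank
\(n+u\) and corank \(j\), and \(c_l\) is parallel to \(p_l\) in \(N/F'\).
For a tuple \(\sigma\) outside \(F'\), let \(\bar\sigma\) be obtained by
replacing each \(c_l\) by \(p_l\). Define
\[
 a_I=\frac{\psi_{\bar I}\,f}{d_1\cdots d_u}\in\cL(F').
\]

\emph{The module \(K\).} Exchanging \(c_l\) and \(d_l\) is an involution
\(s_l\) of \(Y=Y(N)\). These involutions generate a group
\(T\cong(\mathbb Z/2)^u\). We have
\(U_{E_0}\cong\A^{n+j}\times(\PP^1)^u\). The composition factors of
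\(\nabla\) on this open set are twisted constant modules on the sets
\(\{c_l=\infty\text{ for }l\in J\}\), one for each
\(J\subseteq\{1,\dots,u\}\). For \(l\in J\), the involution \(s_l\) fixes
this set pointwise and acts trivially on the factor.

Let \(K\subseteq\nabla\) be the image of the extension by zero of
\(\nabla|_{U_{E_0}}\). This extension functor is exact, and the factor
\(J=\varnothing\) has image \(\IC\). So \(K/\IC\) has the following
property.
\begin{itemize}
\item[\((*)\)] There is a \(T\)-stable filtration such that, for each
graded piece, some \(s_l\) fixes its support pointwise and acts trivially
on it.
\end{itemize}
Also \(K=\nabla\) on \(U_{E_0}\), and \(K=\IC\) where all \(d_l\) are
finite.

\emph{The cocycle condition.} Let \(\sigma\) be a spanning \((j+1)\)-set
of \(N/F'\) with \(\varphi_\sigma=(d\psi)_{\bar\sigma}\neq0\). Let
\(G\supseteq\sigma\) be transversal to \(F'\). We claim that \(G\)
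contains \(\bar\sigma\). Suppose that \(c_l\in\sigma\). Computing
\(\varphi_\sigma\) with \(p=p_l\) kills all terms whose index contains
\(p_l\). So \(\sigma\setminus c_l\) is a basis of \(N/F'\). Hence some
combination of \(\sigma\), with coefficient \(1\) at \(c_l\), lies in
\(\spn{F'}\). Its coefficient at \(d_l\) is \(-1\), and it lies in
\(\spn{G\cap F'}\) by transversality. Thus \(d_l\in G\), and so
\(p_l\in G\). This proves the claim.

It follows that \(\varphi_\sigma\in\spn G\). If \(G\supseteq F\), then
\(G\supseteq E_0\) and \(K=\nabla\) on \(U_G\). Otherwise choose
\(h\in F\setminus G\) and write
\[
 (da)_\sigma=\frac{\varphi_\sigma}{h}\cdot\frac{hf}{d_1\cdots d_u}.
\]
Lemma~\ref{lem:criterion} gives \((da)_\sigma\in\Gamma_\sigma(K)\). We
can therefore apply Proposition~\ref{prop:cech} to \(F'\) with
\(\Omega=Y_F\times\A^u\), obtaining \(\cS\), \(\lambda\) and \(\Theta\).

\emph{Conclusion.} The target of \(\Theta\) is
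\((\nabla_F/W_{n+j}\nabla_F)\boxtimes\Q[u]\). Since \(2n>n+j\), dividing
by \(W_{n+j}\) does not change \(\Top_n(\nabla_F)\). By the K\"unneth
formula, the class of \(a(z)=\varphi f/(d_1\cdots d_u)\) is nonzero.
In~(1), we take \(K'\) to be the preimage in \(\nabla_F\) of the image of
\(\Theta\).

For~(2), put \(\cT=\sum_{s\in T}s\cS\subseteq\nabla/K\). This module is
bounded by \(n+u\) and supported on \(Z\). For \(s\neq1\), the module
\(s\cS\) vanishes where all \(d_l\) are finite. So
\(\sum_s\operatorname{sgn}(s)\,s\lambda\neq0\), where
\(\operatorname{sgn}(s_l)=-1\) for all \(l\). Thus the character
\(\operatorname{sgn}\) appears in the multiplicity space of
\(\delta(-n-u)\) in \(\cT\).

Let \(\widetilde\cT\) be the preimage of \(\cT\) in \(\nabla/\IC\), and
let \(\cT'\) be its largest submodule supported on \(Z\). If \(\iota\) is
the inclusion of \(Y\setminus Z\), then
\[
 \widetilde\cT/\cT'\subseteq\cH^0\iota_*\iota^*\widetilde\cT
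 =\cH^0\iota_*\iota^*(K/\IC).
\]
The right side inherits property \((*)\). So \(\operatorname{sgn}\) does
not appear in its multiplicity space of \(\delta(-n-u)\). Hence
\(\delta(-n-u)\) occurs in \(\cT'\).
\end{proof}

The case \(u=0\), together with Lemma~\ref{lem:top}(3), gives a criterion
which does not require regularity.

\begin{corollary}\label{cor:middle}
Let \(M\) be a connected matroid of rank \(2k+1\geq3\), representable
over \(\Q\). If \(M|F\) and \(M/F\) are connected for some flat \(F\) of
rank \(k+1\), then \(\tau(M)>0\).
\end{corollary}

\section{Contractions and series classes}\label{sec:contraction}

Let \(G\) be a flat. A closed union of orbits \(Z\subseteq Y\) is
\emph{free from \(G\)} if, for every \(O_H\subseteq Z\), the set
\(H\cup G\) is a flat and is the direct sum of \(H\) and \(G\). We then
regard \(Z\) also as a subvariety of \(Y(N/G)\).

\begin{lemma}[Contraction]\label{lem:contract}
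Let \(N\) be connected, let \(G\neq E\) be a flat, and let \(Z\) be free
from \(G\). Let \(\IC\subseteq K\subseteq\nabla\) and \(2b>r\). If
\(\delta(-b)\) occurs in a submodule \(\cS\subseteq K_{/G}/\IC_{/G}\)
supported on \(Z\), then it occurs in a submodule of \(K/\IC\) supported
on \(Z\).
\end{lemma}

\begin{proof}
First let \(G=\{e\}\), assuming only that \(N\) is simple and \(e\) is
not a coloop. Then \(Y\) contains \(Z\times\PP^1\). Write \(\iota\) for
the inclusion of \(U_e\). The inclusion of \(\cS\boxtimes\Q[1]\) over
\(U_e\) gives by adjunction a morphism
\begin{equation}\label{eq:adjunction}
 \iota_!(\cS\boxtimes\Q[1])\longrightarrow K/\IC.
\end{equation}
Its source has a submodule \(\cS\), supported on \(Z\times\{\infty\}\),
with quotient \(\cS\boxtimes\Q_{\PP^1}[1]\). Let \(\cK\subseteq\cS\) be
the kernel of~\eqref{eq:adjunction} on this submodule. Then
\(\cK\boxtimes\Q_{\PP^1}[1]\) embeds in \(\nabla/\IC\).

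The projection \(\kappa\colon Y\to Y(N\setminus e)\) has fibres of
dimension at most one, so \(\cH^{-1}\kappa_*\) is left exact. Since
\(\kappa_*\nabla=\nabla(N\setminus e)\) is a module, we get
\[
 \cK\subseteq\cH^{-1}\kappa_*(\nabla/\IC)\subseteq\cH^0\kappa_*\IC.
\]
Thus \(\cK\) is pure of weight \(r\). So~\eqref{eq:adjunction} is
injective on the multiplicity space of \(\delta(-b)\), and \(\cS/\cK\) is
the required submodule.

For general \(G\neq\varnothing\), choose a hyperplane \(G'\) of \(N|G\)
whose span does not contain \(\Lambda(G)\). Then \(G\setminus G'\) is not
a coloop of the simplification of \(N/G'\). Pass from \(N/G\) to \(N/G'\)
by the first case, and continue by induction on \(\rk G\).
\end{proof}

For the next lemma, let \(N_0\) be simple and connected, with ground set
\(E_0\). Let \(\Sigma\subsetneq E_0\) consist of at least three elements
which are pairwise in series. Obtain \(N\), of rank \(r\), by attaching
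ears at distinct elements of \(E_0\), and let \(m\) of their bases lie in
\(\Sigma\). Choose \(0\neq f_0\in\cB(N_0)\) and extend it to
\(f\in\cB(N)\) by Lemma~\ref{lem:forms}.

\begin{lemma}[Series classes]\label{lem:series}
Put \(s=|\Sigma|+m-1\). Let \(1\leq i<s\) and \(2i<r\), and suppose
\(i\leq s-2\) if \(m>0\). There are distinct \(c_0,c_1\in\Sigma\) with
the following property. If \(K\subseteq\nabla\) and
\(\varphi f\in\Top_r(K)\) for some
\[
 \varphi\in\spn{E_0}\setminus\spn{E_0\setminus\{c_0,c_1\}},
\]
then \(\delta(i-r)\) occurs in \(K\).
\end{lemma}

\begin{proof}
Choose \(c_0,c_1\) both with ears if \(m\geq2\), and both without ears
otherwise. Rescale so that every linear relation on \(E_0\) has equal
coefficients on \(\Sigma\).

A basis of \(N_0\) omits at most one element of \(\Sigma\). So for every
linear form \(x\), the function \(xf_0\prod_{c\in\Sigma}c\) is a
polynomial of degree at most one on general translates of
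\(V_{E_0\setminus\Sigma}\). Therefore
\begin{equation}\label{eq:series-form}
 f_0=g\Big/\prod_{c\in\Sigma}c,
\end{equation}
where \(g\) depends only on the forms in \(E_0\setminus\Sigma\).
Exchanging \(c_0\) and \(c_1\), together with their ears, is a linear
automorphism \(\theta\) of the arrangement which fixes \(f\). The form
\(\varphi-\theta\varphi\) is a nonzero multiple of \(c_0-c_1\). The same
twists of \(\delta\) occur in \(K\) and in \(K+\theta K\), so we may
assume that
\[
 (c_0-c_1)f\in\Top_r(K).
\]

\emph{Case 1: \(m\leq1\) or \(i\geq2\).} We choose a flat \(G\) of rank
\(i\) with \(c_1\in G\) and \(c_0\notin G\). If \(m\leq1\), take \(i\)
elements of \(\Sigma\setminus c_0\) without ears. If \(m\geq2\), take
elements of \(\Sigma\setminus c_0\) together with their ears, starting
with \(c_1\), until the rank is \(i\) or \(i-1\). In the latter case add
one element of the ear at \(c_0\).

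Let \(H\) be a flat of \(N/G\) avoiding \(c_0\). A relation on
\(H\cup G\) has equal coefficients on the two elements of each ear, so it
induces a relation on \(E_0\). The induced coefficient vanishes at
\(c_0\), and hence on all of \(\Sigma\). Thus \(H\cup G\) is a direct
sum, and the union \(Z\) of these orbits \(O_H\) is free from \(G\).

Take the iterated residue of \((c_0-c_1)f\) along \(G\), using ear
elements first. By~\eqref{eq:series-form} it is \(c_0\bar f\) with
\(0\neq\bar f\in\cB(N/G)\). By~\eqref{eq:res} it lies in
\(\Top_{r-i}(K_{/G})\). Lemma~\ref{lem:criterion}, applied to \(N/G\)
with \(j=0\) and \(\sigma=\{c_0\}\), shows that it also lies in
\(\Top_{r-i}(\IC_{/G}^{c_0})\). So \(\delta(i-r)\) occurs in
\[
 (K_{/G}\cap\IC_{/G}^{c_0})/\IC_{/G},
\]
which is supported on \(Z\). Now apply Lemma~\ref{lem:contract}.

\emph{Case 2: \(m\geq2\) and \(i=1\).} Here \(r\geq4\). For a module
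\(L\) bounded by \(r\), only the factors \(\IC_h(1-r)\), with \(h\in E\),
and \(\delta(1-r)\) contribute to weight \(2r-2\) of \(H^*(X,L)\). So
there is a natural exact sequence
\begin{equation}\label{eq:germs}
 0\longrightarrow\Gr_{2r-2}H^{-1}(X,L)\longrightarrow
 \bigoplus_{h\in E}\Top_{r-1}(L_{/h})\xrightarrow{\ J\ }\mu(L),
\end{equation}
where \(\mu(L)\) is the multiplicity space of \(\delta(1-r)\). The first
map takes germs along the orbits \(O_h\). For \(L=\nabla\), the germ at
\(h\) is the ring map \(H^*(U(N))\to H^*(U(N/h))\) which kills
\(\dlog h\) and preserves the other generators.

Let \(\{e,e'\}\) be the ear at \(c_1\) and put
\(N_1=N\setminus\{e,e'\}\). This is the simplification of both \(N/e\)
and \(N/e'\). Put \(\omega=\Res_e((c_0-c_1)f)\), and suppose that
\(\mu(K)=0\). By~\eqref{eq:res} and~\eqref{eq:germs}, some
\(\rho\in H^{r-1}(U(N))\) has germ \(\omega\) at \(e\) and germ zero at
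all other elements. Write uniquely
\[
 \rho=\rho_0+\rho_1\wedge\dlog e+\rho_2\wedge\dlog e',\qquad
 \rho_0,\rho_1,\rho_2\in H^*(U(N_1)).
\]
The germs at \(e\) and \(e'\) give
\(\omega=(\rho_2-\rho_1)\wedge\dlog c_1\). For \(h\neq c_1\) in \(N_1\),
the pair \(\{e,e'\}\) is still an ear of \(N/h\), so \(\rho_1\) and
\(\rho_2\) have germ zero at \(h\). Thus the only nonzero germ of
\(\rho_2-\rho_1\) is \(\pm\Res_{c_1}\omega=\pm c_0\bar f\), at \(c_1\).
The sequence~\eqref{eq:germs} for \(N_1\) gives \(J(c_0\bar f)=0\).

On the other hand, let \(\cS=\IC^{c_0}/\IC\) on \(Y(N_1/c_1)\). As in
Case~1, its support is free from \(c_1\), and \(c_0\bar f\) is a nonzero
element of \(\Top_{r-2}(\cS)\). The source of the corresponding
morphism~\eqref{eq:adjunction} has no cohomology on \(X\), because the
extension by zero of \(\Q\) from \(\PP^1\setminus\{0,\infty\}\) to
\(\PP^1\setminus\{0\}\) has none. Hence its map \(J\) is injective. Since
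\(2(r-2)>r-1\), the morphism~\eqref{eq:adjunction} to
\(\nabla(N_1)/\IC\) is injective on \(\mu\). So \(J(c_0\bar f)\neq0\), a
contradiction.
\end{proof}

\section{Parallel connections}

\begin{lemma}\label{lem:parallel}
To each regular matroid \(M\) with an element \(p\), one can assign
integers \(R_m(M,p)\geq0\), for \(m\geq1\), with the following
properties. We have \(R_1(M,p)=\tau(M)\). For a triangle, \(R_2=1\) and
all other \(R_m\) vanish. If \(M\) is the parallel connection of \(M_1\)
and \(M_2\) at \(p\), then
\[
 \tau(M)=\sum_mR_m(M_1,p)\,R_m(M_2,p).
\]
\end{lemma}

\begin{proof}
For flats \(F\subseteq G\), put
\[
 P(F,G)=y^{\rk F-\rk G}P_{(M|G)/F}(y^2),\qquad
 Z(F,G)=\sum_{F\subseteq H\subseteq G}y^{\rk H-\rk F}P(H,G).
\]
Then \(Z(F,G)\) is invariant under \(y\mapsto y^{-1}\)~\cite{PXY} and is
multiplicative under direct sums. In what follows, \(F\) and \(G\) range
over flats avoiding \(p\). Define \(A(G)\in y^{-1}\mathbb Z[y^{-1}]\) and
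\(R_m\) by
\[
 P(F,E)=\sum_{G\supseteq F}P(F,G)A(G),\qquad
 A(\varnothing)=\sum_m(-1)^{m-1}R_m\,y^{-m}.
\]
The first equation expands the restriction of \(\IC\) to
\(Y\setminus U_p\) in the classes of simple modules. Since the inclusion
of \(U_p\) is affine, this restriction shifted by \([-1]\) is a module.
The integers \(R_m\) are the multiplicities of twists of \(\delta\) in
it, so they are nonnegative. Comparing coefficients of \(y^{-1}\) gives
\(R_1=\tau(M)\). For a triangle, \(A(\varnothing)=-y^{-2}\).

Summing the defining equations gives
\[
 \sum_{G\supseteq F}Z(F,G)A(G)=Z(F,E)-y\,Z(\cl(F\cup p),E).
\]
Put \(R(G)=\bigl(A(G)(y^{-1})-A(G)(y)\bigr)/(y-y^{-1})\). Then
\[
 \sum_{G\supseteq F}Z(F,G)R(G)=Z(\cl(F\cup p),E),
\]
and this system determines \(R\). In a parallel connection, the flats
avoiding \(p\) are the direct sums of such flats of \(M_1\) and \(M_2\),
and \(M/p=M_1/p\oplus M_2/p\). Hence \(R(\varnothing)\) is
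multiplicative. We have \(R(\varnothing)=\sum_m(-1)^{m-1}R_m[m]\), where
\([m]=(y^m-y^{-m})/(y-y^{-1})\). The coefficient of \([1]\) in \([a][b]\)
is \(1\) if \(a=b\) and \(0\) otherwise. This gives the formula.
\end{proof}

\begin{proposition}\label{prop:reduction}
Suppose that \(\tau=0\) for some connected regular matroid of odd rank.
Then there is such a matroid of rank at least \(5\) which is obtained
from a simple \(3\)-connected regular matroid \(B\) of rank at least
\(2\) by attaching ears at distinct elements.
\end{proposition}

\begin{proof}
Take a simple example \(M\) of least rank \(r\), and among these one with
the most elements. Clearly \(r>1\). In rank \(3\), \(\tau=0\) means that
\(M\) is modular~\cite[Section~2]{GPY}. Then \(M\) is a projective plane,
which is not regular. So \(r\geq5\).

A \(2\)-separation writes \(M\) as \(M'\setminus p\), where \(M'\) is a
parallel connection at \(p\) of connected regular matroids of rank at
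least \(2\). Suppose that \(M'\) is simple. The deletion
formula~\cite[Theorem~2.8]{BV} reads
\[
 P_{M'}=P_M-tP_{M'/p}
 +\sum_F\tau(M'/(F\cup p))\,t^{(\crk F)/2}P_{M'|F},
\]
where \(p\notin F\) and both \(F\) and \(F\cup p\) are flats. Such a flat
\(F\cup p\) contains neither side. So \(M'/(F\cup p)\) is disconnected
and has \(\tau=0\). It follows that \(\tau(M')=0\), contrary to the
choice of \(M\).

Thus \(M\) is itself a parallel connection of simple connected regular
matroids \(M_1,M_2\), with ranks \(r_1,r_2\geq2\) and \(r_1+r_2=r+1\). If
both ranks are odd, Lemma~\ref{lem:parallel} gives
\(\tau(M)\geq\tau(M_1)\tau(M_2)>0\). Suppose that both are even and at
least \(4\). Attaching an ear to \(M_i\) at \(p\) gives a matroid of odd
rank less than \(r\) with \(\tau=R_2(M_i,p)\). So both numbers
\(R_2(M_i,p)\) are positive, and again \(\tau(M)>0\). Therefore every
\(2\)-separation has a side consisting of an ear, possibly with its base.

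A two-element cocircuit meeting a triangle lies in it, and a triangle
containing two such cocircuits is a component. So the ears are disjoint
and contain no base of an ear. Two ears with a common base would give a
\(2\)-separation with both sides of rank at least \(3\). So the bases are
distinct. Deleting all ears leaves a connected matroid \(B\) of rank at
least \(2\). A \(2\)-separation of \(B\) would extend to one of \(M\)
with at least two elements of \(B\) on each side. Hence \(B\) is
\(3\)-connected.
\end{proof}

\section{Regular matroids}

Let \(B\) be a simple \(3\)-connected binary matroid of rank at least
\(2\). Call a nonempty flat \(F\) \emph{good} if \(B|F\) and \(B/F\) are
connected. This includes \(F=E(B)\). A pair \(F^-\supset F\) of good
flats is a \emph{hyperplane step} if \(F\) is a hyperplane of \(B|F^-\).
It is a \emph{series step} if \(F^-\setminus F\) consists of at least
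three elements which are pairwise in series in \(B|F^-\).

We use a theorem of Lemos~\cite{Le}: in a \(3\)-connected binary matroid
with at least four elements, the non-separating cocircuits avoiding an
element \(p\) span a hyperplane of the cocircuit space. Equivalently, the
spans of the connected hyperplanes containing \(p\) intersect in
\(\spn p\).

\begin{lemma}\label{lem:step}
Every good flat \(F^-\) of rank at least \(2\) begins a step. If \(F^-\)
is a triangle, then at least two of its elements can serve as \(F\).
\end{lemma}

\begin{proof}
In this proof, spans are taken over \(\mathbb F_2\). Put \(N=B|F^-\) and
\(\Lambda=\Lambda(F^-)\). If \(N=B\), take any connected hyperplane.
Otherwise \(\Lambda\neq0\). Let \(F\) be a connected flat of \(N\) of one
of the two required shapes. Then \(N/F\) is a parallel class or a
circuit. Since \(B/F^-\) is connected, \(F\) is good unless
\(F^-\setminus F\) is a separator of \(B/F\), that is, unless
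\(\Lambda\subseteq\spn F\).

If \(N\) is a circuit, all but at most one of its elements can serve as
\(F\). If \(N\) is \(3\)-connected with at least four elements, the spans
of its connected hyperplanes intersect in zero, and one of them can
serve.

Otherwise take a leaf \(L\) of the canonical tree decomposition of
\(N\)~\cite[Section~8.3]{Ox}, with basepoint \(p\), and put
\(S=E(L)\setminus p\). We have
\(\Lambda\not\subseteq\spn{F^-\setminus S}\), since otherwise \(S\) would
be a side of a \(2\)-separation of \(B\). As \(N\) is simple, \(L\) is
not a cocircuit. If \(L\) is a circuit, its neighbour in the tree is not.
Then \(F=F^-\setminus S\) is connected and gives a step. If \(L\) is
\(3\)-connected with at least four elements, each connected hyperplane
\(H\ni p\) of \(L\) gives a connected hyperplane
\((H\setminus p)\cup(F^-\setminus S)\) of \(N\). By Lemos' theorem their
spans intersect in \(\spn{F^-\setminus S}\). So one of them does not
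contain \(\Lambda\).
\end{proof}

\begin{theorem}[Non-degeneracy]\label{thm:main}
Let \(M\) be a connected regular matroid of rank \(r\geq1\). Then the
coefficient of \(t^i\) in \(P_M(t)\) is positive for all
\(0\leq i<r/2\).
\end{theorem}

\begin{proof}
For every flat \(F\), the difference \(P_M-P_{M/F}\) has nonnegative
coefficients~\cite{BHMPW}. By Lemma~\ref{lem:three}, \(M\) has a
connected contraction of rank \(2i+1\). So it suffices to prove
\(\tau(M)>0\) for \(r=2k+1\). By Proposition~\ref{prop:reduction}, we may
assume that \(k\geq2\) and that \(M\) is obtained from \(B\) by attaching
ears at distinct elements. Represent \(M\) over \(\Q\). By
Lemma~\ref{lem:top}(3), we must show that \(\delta(-k-1)\) occurs in
\(\nabla(M)\).

For a flat \(F\) of \(B\), let \(\widehat F\) be its union with the ears
based in \(F\). This is a flat of \(M\). Let \(o(F)\) be the number of
the remaining ears, and put
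\[
 h(F)=\crk_M\widehat F=\crk_BF+o(F).
\]
If \(F\) is good, then \(M|\widehat F\) and \(M/\widehat F\) are
connected. This remains true after deleting ears based outside \(F\).

Call a step \(F^-\supset F\) \emph{crossing} if \(h(F^-)<k\leq h(F)\)
and, for a hyperplane step, \(\rk\widehat F\geq2\). Starting from any
good flat with \(h<k\), Lemma~\ref{lem:step} leads to a crossing step.
Indeed, flats of rank one have \(h\geq2k-1\). Moreover, a triangle with
\(h<k\) carries at least two ears, so we can step to the base of one of
them.

\emph{The starting flat.} Let \(m\) be the maximum of \(o(F)-o(F^-)\)
over all crossing hyperplane steps, with \(m=0\) if there are none. We
show that either \(\delta(-k-1)\) occurs in \(\nabla(M)\), or there is a
good flat \(F_0\) with
\begin{equation}\label{eq:start}
 h(F_0)<k,\qquad o(F_0)\geq m,\qquad
 o(F_0)\geq1\text{ if \(M\) has an ear}.
\end{equation}
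If there are no ears, take \(F_0=E(B)\). If \(m=0\) and there is an ear,
let \(F_0\) be a connected hyperplane of \(B\) avoiding its base. Then
\(\rk\widehat F_0\geq2\), because a triangle \(B\) must carry three ears.
This step is not crossing, since \(m=0\), and so \(h(F_0)<k\).

Suppose that \(m\geq1\), and let \(F^-\supset F\) attain the maximum.
Choose a hyperplane \(H\) of \(B\) with \(H\cap F^-=F\). Let \(F_0\) be
the component of \(B|H\) containing \(F\), and put \(G_0=H\setminus F_0\)
and \(C=E(B)\setminus H\). A component of \(B/F_0\) disjoint from the
cocircuit \(C\) would lie in \(G_0\) and be a separator of \(B\). So
\(F_0\) is good. At least \(m\) ears are based in \(C\).
Thus~\eqref{eq:start} holds if \(h(F_0)<k\).

Otherwise put \(u=h(F_0)-k\), so that \(0\leq u\leq h(F)-k\leq m\).
Select \(u\) ears based in \(C\). Let \(G\) consist of \(\widehat G_0\)
and one element from each of the other ears based in \(C\). Up to
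parallel elements, \(M/G\) is obtained by attaching the selected ears to
a matroid \(N_0\) in which \(\widehat F_0\) is a connected hyperplane.
Its rank is \(k+1-u\geq\rk\widehat F\geq2\). The set \(C\) has rank at
least \(2\) in \(B/G_0\), since \(F_0\) is not a separator of \(B\). So
\(N_0\) is connected, and Proposition~\ref{prop:flat}(2) applies with
\(j=1\). The resulting set \(Z\) is free from \(G\). Indeed,
\(\widehat F_0\) and \(\widehat G_0\) have independent spans, and at most
one element of each ear based in \(C\) is involved. By
Lemma~\ref{lem:contract}, \(\delta(-k-1)\) occurs in \(\nabla(M)\).

\emph{The crossing step.} We may now assume~\eqref{eq:start}. Descend
from \(F_0\) to a crossing step \(F^-\supset F\), and put \(u=h(F)-k\).
Note that \(o(F^-)\geq o(F_0)\). Suppose first that
\begin{equation}\label{eq:enough}
 \begin{gathered}
 o(F)\geq2u,\text{ and some \(u\) ears have bases outside \(F\)}\\
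 \text{which are parallel in \(B/F\).}
 \end{gathered}
\end{equation}
Select these \(u\) ears and \(u\) further ears based outside \(F\). Let
\(G\) consist of one element from each further ear, and obtain \(N_0\)
from \(M\) by deleting all \(2u\) ears. In \(N_0\), the flat
\(\widehat F\) has rank \(k+1-u\) and corank \(k-u\geq1\). Up to parallel
elements, \(M/G\) is \(N_0\) with the selected ears attached. Apply
Proposition~\ref{prop:flat}(2). The flats of \(Z\) avoid the bases of the
further ears, so \(Z\) is free from \(G\). Lemma~\ref{lem:contract} shows
that \(\delta(-k-1)\) occurs in \(\nabla(M)\).

For a hyperplane step,
\[
 u\leq o(F)-o(F^-)\leq m\leq o(F^-),
\]
and all elements of \(F^-\setminus F\) are parallel in \(B/F\).
So~\eqref{eq:enough} holds. For a series step, put
\(\Sigma=F^-\setminus F\). Then~\eqref{eq:enough} holds if \(u=0\). It
also holds if \(u=1\) and \(\Sigma\) carries an ear, since then
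\(o(F^-)\geq1\).

In the remaining cases put \(i=k-h(F^-)\) and \(s=h(F)-h(F^-)=i+u\). The
matroid \(B\) has at least four elements and hence no series pair. So
\(F^-\neq E(B)\), and \(\widehat{F^-}\) has rank \(k+1+i\) and corank
\(k-i\geq1\). The hypotheses of Lemma~\ref{lem:series} hold for
\(M|\widehat{F^-}\). Let \(f,c_0,c_1\) be as in that lemma. Since
\(\{c_0,c_1\}\) is not a series pair of \(B\), the space
\(\Lambda(\widehat{F^-})=\Lambda(F^-)\) is not contained in
\(\spn{F^-\setminus\{c_0,c_1\}}\). Choose a vector \(v\) annihilated by
the second space and not by the first. Proposition~\ref{prop:flat}(1)
gives \(\varphi\) and \(K'\) to which Lemma~\ref{lem:series} applies.
Hence \(\delta(-k-1)\) occurs in \(K'\). Its weight is \(r+1\), so it
also occurs in \(\nabla(M)\).
\end{proof}

\section{Examples}

The following graphs illustrate the three ways in which the argument can
end.

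\begin{example}[Complete graphs]
In \(K_{2k+2}\), a subgraph \(K_{k+2}\) is a flat of rank \(k+1\) with
connected restriction and contraction. Corollary~\ref{cor:middle} applies
directly.
\end{example}

\begin{example}[Wheels]
In the wheel of rank \(2k+1\geq5\), the rim is a connected hyperplane.
Its only nonempty proper connected flats are single edges, so a descent
through the rim skips rank \(k+1\). Lemma~\ref{lem:series} with \(i=k-1\)
supplies the missing composition factor.
\end{example}

\begin{example}[A triangle with three ears]
This graph is a hexagon with three chords, and it has rank \(5\). Each of
its connected flats of rank \(3\) has a disconnected contraction. In the
proof of Theorem~\ref{thm:main}, the flat \(\widehat F_0\) is one outer
triangle, one further ear is selected, and an element of the last ear is
contracted. Applying the deletion formula to the chords gives
\[
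 P(t)=(1+9t+5t^2)-t(1+2t)-2t(1+t)=1+6t+t^2.
\]
So the bound \(\tau\geq1\) is attained here.
\end{example}

\end{document}
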